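\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\MM}{\mathbb M}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bU}{\mathbf U}
\newcommand{\bP}{\mathbf P}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Crit}{Crit}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\van}{\mathrm{van}}

\begin{document}

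\title{The sources of the exceptional components of the Noether--Lefschetz locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a common Hodge-theoretic explanation, in every degree $d\geq5$, for all
exceptional components of the Noether--Lefschetz locus of surfaces in $\PP^3$.
They are Noether--Lefschetz loci of finitely many sub-variations of Hodge
structure, each of which stays constant along deformations fixing a quartic
section. For all but finitely many components the constant part contains a
holomorphic $2$-form, as it does in Voisin's counterexample to Harris's
conjecture. We then show that this form need not come from a map to another
surface: for $d=10n\geq300$ there are infinitely many exceptional components whose
very general member dominates no other surface of positive geometric genus.
These results answer a question of Baldi, Klingler and Ullmo, who asked to what
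extent Voisin's construction accounts for the failure of Harris's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are complex, and $d\geq5$. Write $S^k$ for the space of forms of
degree $k$ in four variables. Let $U_d\subset S^d$ be the set of those $F$ for
which the surface $X=\{F=0\}\subset\PP^3$ is smooth. The primitive cohomology
groups $V=H^2(X,\Q)_{\mathrm{prim}}$ form a variation of Hodge structure $\VV$ on
$U_d$. The \emph{Noether--Lefschetz locus} of a variation of weight two is the set
of points at which it has a non-zero Hodge class. That of $\VV$ is denoted by
$\NL_d$. It has countably many irreducible components $Y$, and by Green and Voisin
\cite{Gr88,Vo88} they satisfy
\[
 d-3\leq \codim Y\leq p_g=\binom{d-1}{3}.
\]

\begin{defi}
The \emph{excess} of $Y$ is $e(Y)=p_g-\codim Y$. The component $Y$ is
\emph{exceptional} if $e(Y)>0$.
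\end{defi}

The components of excess zero are dense in $U_d$ \cite{CHM}, and their existence is
predicted by a count of parameters. The subject of this paper is the reason why
the others exist.

\subsection{Harris's conjecture and a question of Baldi, Klingler and Ullmo}

Harris conjectured that the exceptional components are finite in number
\cite{Gr89}. Voisin \cite{Vo91} found a counterexample in degree $d=4k\gg0$. Her
surfaces are the preimages of quartic surfaces of Picard number at least two under
morphisms $\PP^3\to\PP^3$ given by forms of degree $k$. Baldi, Klingler and Ullmo
\cite{BKU} later deduced from their geometric Zilber--Pink theorem \cite{BKU1} that
the exceptional components are never Zariski dense. Their proof shows that the
closure of these components carries an extra Hodge tensor, but it does not identify
this tensor. They raised the following two questions.

\begin{question}[{\cite[\S1.2 and \S3]{BKU}}]\label{q}
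How far does Voisin's construction account for all infinite families of exceptional
components? Is the Hodge tensor on the closure of such a family algebraic?
\end{question}

Our first result isolates a feature of Voisin's example that is always present. Let
$Q\in S^4$ cut out a smooth curve $B$ on $X$. The surfaces $X'$ with equation
$F'\in F+QS^{d-4}$ all contain $B$. There is an extension of mixed Hodge structures
\begin{equation}\label{ext}
 0\longrightarrow H^1(B,\Q)\longrightarrow M:=H^2(X,B;\Q)\longrightarrow V
 \longrightarrow 0 .
\end{equation}
Let $V'\subset V$ be a sub-Hodge structure and $M'\subset M$ its preimage. Denote by
$C(F,Q,V')$ the analytic germ at $F$ of the set of $F'\in F+QS^{d-4}$ for which
parallel transport $M'\to H^2(X',B;\Q)$ is a morphism of mixed Hodge structures.

\begin{defi}
The sub-Hodge structure $V'$ is \emph{$e$-flexible} if $\dim C(F,Q,V')\geq e$ for
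every such $Q$.
\end{defi}

In other words, $X$ moves in an $e$-dimensional family in which $B$, $V'$ and the
extension between them are all constant. There are two basic examples. The primitive
class of a curve lying on a surface $\{A=0\}$ of degree $d-4$ spans a $1$-flexible
substructure, because of the pencil $F+tQA$. In Voisin's example
$F=\Phi(f_0,\dots,f_3)$, the primitive cohomology of the quartic $\{\Phi=0\}$ is
flexible, because each $f_i$ can be replaced by $f_i+QA_i$.

\begin{thm}\label{A}
For every $d\geq5$ there are finitely many irreducible varieties $W_j$, each with a
finite morphism $\pi_j\colon W_j\to U_d$ and a non-zero sub-variation
$\VV_j\subset\pi_j^*\VV$, with the following property. For every exceptional
component $Y$ of $\NL_d$ there is an index $j$ such that:
\begin{enumerate}
\item $Y$ is the image of a component of the Noether--Lefschetz locus of $\VV_j$;
\item every fibre of $\VV_j$ is $e(Y)$-flexible.
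\end{enumerate}
One always has $h^{2,0}(\VV_j)<p_g$, and $h^{2,0}(\VV_j)>0$ for all but finitely
many $Y$.
\end{thm}

No reducedness assumption is made on $Y$, and $d$ need not be large. Let $J$ be the
Jacobian ideal of $F$ and $R^k=S^k/J^k$.

\begin{cor}\label{B}
All but finitely many exceptional components $Y$ have the following properties, for
every surface $X$ in $Y$.
\begin{enumerate}
\item The transcendental part of $H^2(X,\Q)$ is not a simple Hodge structure.
\item There are non-zero $\omega\in R^{d-4}$ and $G\in R^d$ with $\omega G=0$.
\item There is a smooth projective threefold $Z$, fibred over a curve, which has $X$
as a fibre and whose general fibres are surfaces of degree $d$ through a given
general quartic section of $X$. The image of $H^2(Z)\to H^2(X)$ contains a non-zero
primitive divisor class. It contains a non-zero holomorphic $2$-form, but not all
of them.
\end{enumerate}
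\end{cor}

\begin{cor}\label{C}
Let $W$ be an irreducible component of the Zariski closure of the union of the
exceptional components. If $W$ is not itself an exceptional component, then for every
$X$ in $W$ the transcendental part of $H^2(X,\Q)$ is split non-trivially by a
projector which is a motivated cycle in the sense of Andr\'e \cite{An96}. This
projector is therefore absolute Hodge, and it is algebraic if the standard conjecture
of Lefschetz type holds.
\end{cor}

At the level of Hodge structures, then, Voisin's mechanism is the only one: infinitely
many exceptional components force a transcendental piece of cohomology to stay constant
while the surface moves. One might expect this piece to be pulled back from a second
surface. Our second result shows that this is false.

\begin{defi}
A smooth projective surface $X$ is \emph{primitive} if every dominant rational map
from $X$ to a smooth projective surface of positive geometric genus is birational.
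\end{defi}

\begin{thm}\label{D}
Let $d=10n$ with $n\geq30$. Then $\NL_d$ has infinitely many exceptional components
whose very general member is primitive.
\end{thm}

The examples come from a weighted threefold of degree $10$ birational to
$(A\times C)/\mu_{10}$, where $A$ is a simple abelian surface and $C$ is a varying
plane curve.

\subsection{Remarks and questions}

Harris's conjecture holds for $d=5$ by Voisin \cite{Vo89}. She also treated the
reduced components for $d=6,7$ \cite{Vo90}, and Adhihetty \cite{Ad} has recently
settled $d=6$. For $d=8$ see \cite{Mo}.

Theorem \ref{A} contains the non-density theorem of \cite{BKU}, since $\VV$ has no
proper non-zero sub-variation on a finite cover of $U_d$. Corollary \ref{B}(1) extends
the finiteness, proved in \cite[\S3]{BKU}, of the exceptional components with full
orthogonal monodromy.

A refinement of Harris's conjecture suggested in \cite[\S1.2]{BKU} discards the
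surfaces that are pulled back along self-maps of $\PP^3$. Theorem \ref{D} disproves it,
since pull-backs of quadrics and cubics account for at most two components. It also
disproves every variant that discards weighted pull-backs, Galois covers or other covers
of surfaces with $p_g>0$.

We leave several things open. Our examples have even degree, so they say nothing about
the case of prime degree singled out in \cite{BKU}. Corollary \ref{C} answers the second
half of Question \ref{q} only up to the standard conjectures. We prove nothing about
isolated atypical points, such as those in de Jong's conjecture on Lefschetz pencils
\cite[\S3]{BKU}.

Three earlier ideas enter the proofs. Proposition \ref{lagr} is a version for periods of
Tyurin's observation that restriction from a Fano threefold to an anticanonical K3
surface is Lagrangian; see \cite{Be}. The use of Ax--Schanuel to control leaves of excess
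dimension follows \cite{Gao,BKU1,BU}. Cyclic multiple planes with a simple Albanese
surface and no underlying pencil were found by Artal Bartolo, Cogolludo-Agust\'in and
Libgober \cite{ACL}, and the polynomial $g$ of \S\ref{secg} is a weighted instance of
their phenomenon.

\section{Quartic sections and relative cohomology}

Let $\mathcal U\subset U_d\times S^4$ be the set of pairs $(F,Q)$ for which
$B=\{F=Q=0\}$ is a smooth curve. We have $K_B=\mathcal O_B(d)$, and $B$ has genus
$g_B=2d^2+1$. The groups $M$ of \eqref{ext} form an admissible graded-polarized
variation $\MM$ of mixed Hodge structure on $\mathcal U$. For $\mu\in M_\C$ we always
write $\lambda$ for its image in $V_\C$, and we extend both locally as flat sections.

\subsection{A symmetry of periods}

Identify $M$ with $H_2(X\smallsetminus B,\Q)$. Then $\Fil^1M$ is the annihilator of
$\Fil^2H^2(X\smallsetminus B)=H^0(X,K_X(B))$. The latter space consists of the residues
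of the forms $G\Omega/QF$, where $G\in S^d$ and $\Omega$ generates $K_{\PP^3}(4)$. Fix
$Q$, and let $\tau\in H_3(\PP^3\smallsetminus\{QF=0\},\C)$ be the tube over $\mu$. For
$F'$ near $F$ define $\psi(F')\in(S^d)^*$ and $\varphi(F')\in(S^{d-4})^*$ by
\[
 \psi(F')(G)=\int_\tau\frac{G\,\Omega}{QF'},\qquad
 \varphi(F')(A)=\psi(F')(QA)=\int_\tau\frac{A\,\Omega}{F'} .
\]
Thus $\mu\in\Fil^1$ exactly where $\psi=0$, and $\lambda\in\Fil^1$ exactly where
$\varphi=0$. Differentiating under the integral sign gives, at every $F'$,
\begin{equation}\label{sym}
 d\psi(QA)(G)=-\int_\tau\frac{AG\,\Omega}{F'^2}=d\varphi(G)(A).
\end{equation}
For $\mu\in\Fil^1M$ we let $T(\mu)$ be the germ at $F$ of
$\{\psi=0\}\cap(F+QS^{d-4})$.

\begin{lem}\label{rank}
Let $P$ be a locally closed complex submanifold of $F+QS^{d-4}$ on which $\varphi=0$.
Then $\psi|_P$ has rank less than $g_B$ at every point.
\end{lem}

\begin{proof}
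For $F'\in P$ the functional $\psi(F')$ vanishes on $\C F'+QS^{d-4}$, the space of forms
of degree $d$ vanishing on $B$. So $\psi|_P$ takes values in $H^0(B,K_B)^*$. The locus
$\{\varphi=0\}$ is locally invariant under $\mathrm{GL}_4$, so $d\varphi$ vanishes at
$F'$ on the degree $d$ part of the Jacobian ideal of $F'$. This space has no base point,
so it contains a form $G$ that does not vanish identically on $B$. By \eqref{sym}, the
image of $d(\psi|_P)$ annihilates $G$.
\end{proof}

\begin{lem}\label{closed}
The set $\Sigma_e=\{(F,Q,\mu):\dim T(\mu)\geq e\}$ is Zariski closed in the total space
of the algebraic vector bundle $\Fil^1\MM$ over $\mathcal U$.
\end{lem}

\begin{proof}
An analytic local ring has dimension at least $e$ if and only if its quotient by
$\mathfrak m^{k+1}$ has length at least $\binom{k+e}{e}$ for all $k$. The germ $T(\mu)$
is cut out by the image in $\MM/\Fil^1$ of the flat extension of $\mu$. The Gauss--Manin
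connection is algebraic, so in algebraic frames the Taylor coefficients of these equations
are regular functions of $(F,Q,\mu)$. Each inequality on lengths is therefore a Zariski
closed rank condition.
\end{proof}

\subsection{Moving the quartic}

Fix $F$ and let $Q$ vary. Let $\bP_F\subset\mathrm{GL}(M)$ be the identity component of
the Zariski closure of the resulting monodromy group. It acts trivially on $V$.

\begin{lem}\label{PF}
The group $\bP_F$ acts absolutely irreducibly on $H^1(B,\Q)$, and it fixes no non-zero
vector of $M$.
\end{lem}

\begin{proof}
As $H^1(X)=0$, the group $H^1(B)$ is spanned by vanishing cycles, and $\bP_F$ maps onto
its symplectic group \cite[5.10]{De74}. Choose a Lefschetz pencil through $B$, with
thimbles $\Delta_i\in H_2(X,B)$ and vanishing classes $\delta_i\in H^1(B)$. The $\delta_i$
are conjugate up to sign, hence non-zero, and the $\Delta_i$ span $H_2(X,B)$ \cite{La}.
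The local monodromies act on $M$ by
$\mu\mapsto\mu\pm\langle\mu,\Delta_i\rangle\delta_i$. They are unipotent, so they lie in
$\bP_F$. A fixed vector therefore annihilates every $\Delta_i$ and is zero.
\end{proof}

\subsection{Results from the literature}

Consider an admissible graded-polarized variation of mixed Hodge structure, with an
integral structure, on a smooth irreducible quasi-projective variety $Z$. Trivialize it on
the universal cover. Let $\bG$ be its generic Mumford--Tate group and $\bH$ its connected
algebraic monodromy group. We use the following facts.

\begin{itemize}
\item[(H1)] The group $\bG$ contains the Mumford--Tate group of every fibre, with equality
at very general points, and $\bH$ is a normal subgroup of $\bG$ \cite{An92}. The image of
$\bH$ on each weight-graded piece is semisimple \cite{De71}.
\item[(H2)] A sub-variation on which $\bH$ acts trivially has locally constant Hodge
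filtration \cite{SZ,An92}.
\item[(H3)] In the pure case, each connected component of the space of pairs (point of $Z$,
rational Hodge tensor of a given type) is algebraic and finite over $Z$ \cite{CDK}.
\end{itemize}

The local period map $\wp$ takes values in one orbit $\check D$ of $\bH(\C)$ in the flag
variety. We need the mixed Ax--Schanuel theorem in the following form.

\begin{thm}[Chiu \cite{Ch}, Gao--Klingler \cite{GK}]\label{AS}
Let $\mathcal A\subset\check D$ be an irreducible algebraic subvariety, and let
$T\subset\wp^{-1}(\mathcal A)$ be an irreducible analytic germ which is Zariski dense in
$Z$. Then $\dim T\leq\dim Z-\codim_{\check D}\mathcal A$.
\end{thm}

Call $(F,Q)\in\mathcal U$ \emph{generic} if the Mumford--Tate group of $M$ contains
$\bP_F$. By (H1), for any irreducible subvariety $W\subset U_d$, a very general point of
$W\times S^4$ is generic.

\section{Proofs of Theorem \ref{A} and its corollaries}

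Let $Y$ be an exceptional component. By Baire's theorem there are a small connected open
set $Y^\circ$ in its smooth locus and a non-zero flat rational class $\lambda$ which is a
Hodge class all along $Y^\circ$. Put
\[
 N_Y=\{(F,Q,\mu):F\in Y^\circ,\ (F,Q)\in\mathcal U,\ \mu\in\Fil^1M\text{ lifts }\lambda\}.
\]
This is an affine bundle over a dense open subset of $Y^\circ\times S^4$, and it is a
connected complex manifold.

\begin{prop}\label{lagr}
One has $N_Y\subset\Sigma_{e(Y)}$.
\end{prop}

\begin{proof}
Fix $Q$. Since $\Sigma_{e(Y)}$ is closed, we may assume that the projection
$Y^\circ\to S^d/QS^{d-4}$ has constant rank near $F$. Let $c$ be the codimension of
$T_FY+QS^{d-4}$ in $S^d$. Near $F$, the fibre $P=Y^\circ\cap(F+QS^{d-4})$ is a manifold of
dimension
\[
 \dim Y+p_g-(\dim S^d-c)=e(Y)+c .
\]
Let $QA$ be tangent to $P$ at $F'$. The map $\varphi$ vanishes on $Y^\circ$, so by
\eqref{sym} the functional $d\psi(QA)$ annihilates $T_{F'}Y$. It also annihilates
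$QS^{d-4}$, because $d\psi(QA)(QA')=d\varphi(QA)(A')=0$. Hence $\psi|_P$ has rank at most
$c$ everywhere, and all its fibres have dimension at least $e(Y)$. The fibre through $F$
is contained in $T(\mu)$.
\end{proof}

The next statement is the main step. It is essential that it applies to arbitrary complex
classes $\mu$.

\begin{prop}\label{key}
Let $(F,Q)$ be generic, let $\mu\in\Fil^1M$, and let $T$ be an irreducible component of
$T(\mu)$. Then there is a rational sub-Hodge structure $V_0\subset V$ such that
$\lambda\in V_0\otimes\C$ and $T\subset C(F,Q,V_0)$.
\end{prop}

\begin{proof}
Let $Z$ be a resolution of the Zariski closure of $T\times\{Q\}$ in $\mathcal U$, and
replace $T$ by its strict transform. Trivialize $\MM$ along $T$, and let
$\bG,\bH\subset\mathrm{GL}(M)$ be the groups attached to $\MM$ on $Z$. By (H1), $\bG$
contains $\bP_F$.

The curve $B$ is constant on $Z$, so $\bH$ acts trivially on $H^1=H^1(B,\Q)$. The kernel
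$\bU$ of the action of $\bH$ on $V$ is then a vector subgroup of $\Hom(V,H^1)$. It is
normalized by $\bG$. In particular it is stable under $\bP_F$, which acts only on the
target. By Lemma \ref{PF},
\[
 \bU=\Hom(V/V_0,H^1)
\]
for a rational subspace $V_0\subset V$. This subspace is stable under $\bG$, so it is a
sub-Hodge structure at every point.

\smallskip
\emph{Step 1: $\bH$ acts trivially on the preimage $M_0$ of $V_0$.} The action on $M_0$
factors through the semisimple group $\bH/\bU$. Let $M_1$ be the sum of the non-trivial
simple $\bH$-submodules of $M_0$. It is stable under $\bG$ and meets $H^1$ trivially. So it
embeds $\bP_F$-equivariantly in $V$, and $\bP_F$ fixes it pointwise. Lemma \ref{PF} gives
$M_1=0$, as required. By (H2) it follows that $T\subset C(F,Q,V_0)$.

\smallskip
\emph{Step 2: $\lambda\in V_0\otimes\C$.} Suppose not. Then $u\mapsto u(\lambda)$ maps
$\bU(\C)$ onto $H^1_\C$. Choose a subspace $U'\subset\bU(\C)$ which it maps isomorphically
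to $H^1_\C/\Fil^1$; thus $\dim U'=g_B$. Consider the closed subvarieties
\[
 \mathcal A=\{\mu\in\Fil^1M\}\subset\mathcal B=\{\lambda\in\Fil^1V\}\subset\check D .
\]
At a point of $\mathcal B$, the class of $\mu$ modulo $\Fil^1$ lies in $H^1_\C/\Fil^1$.
Moving the point by $u\in U'$ subtracts $u(\lambda)$ from this class. Hence the action map
$U'\times\mathcal A\to\mathcal B$ is an isomorphism.

Take a general point $t\in T$. Near $t$, the variety $Z$ is a submanifold of $F+QS^{d-4}$
and the zero set of $\psi$ on $Z$ is $T$. Let $\mathcal A'$ be an irreducible component of
$\mathcal A$ containing $\wp(T)$. Let $P$ be an irreducible component of the germ of
$\wp^{-1}(U'\mathcal A')$ at $t$. As $\check D$ is smooth, Theorem \ref{AS} gives
\[
 \dim P\geq\dim Z-\codim\mathcal A'+g_B\geq\dim T+g_B .
\]
The fibre of $\psi|_P$ through $t$ lies in $T$, so $\psi|_P$ has generic rank at least
$g_B$. But $\varphi=0$ on $P$, because $\wp(P)\subset\mathcal B$. This contradicts Lemma
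\ref{rank}.
\end{proof}

\begin{lem}\label{torelli}
Fix $F$ and let $Q$ be general. Suppose that a sub-Hodge structure $V'\subset V$ stays
constant along a positive-dimensional germ at $F$ in $F+QS^{d-4}$. Then some non-zero
$G\in R^d$ annihilates $V'^{\,2,0}\subset R^{d-4}$, and $h^{2,0}(V')<p_g$.
\end{lem}

\begin{proof}
Let $G\in QS^{d-4}$ be a non-zero Zariski tangent vector to the germ. By Griffiths'
description of the derivative of the period map \cite[Ch.~6]{VoB}, we have
$G\cdot V'^{\,2,0}=0$ in $R^{2d-4}$. Since $\dim J^d\leq16<\dim S^4$, a general $Q$ divides
no non-zero element of $J^d$. So $G\neq0$ in $R^d$. By Macaulay duality $G$ does not
annihilate all of $R^{d-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Fix $e$ with $1\leq e\leq p_g$. Take the Zariski closure in $\Fil^1\MM$ of the union of the
$N_Y$ with $e(Y)=e$. It has finitely many irreducible components, and each $N_Y$ lies in one
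of them. We attach a pair $(W_j,\VV_j)$ to each such component $\Sigma$.

By Lemma \ref{closed} and Proposition \ref{lagr}, $\Sigma\subset\Sigma_e$. Moreover $\Sigma$
is the closure of the union of the $N_Y$ that it contains. It therefore dominates
$W\times S^4$, where $W\subset U_d$ is the closure of the union of the corresponding
components $Y$.

Let $\widetilde\Sigma\to\Sigma$ be a resolution. On its universal cover the tautological
class $\lambda$ is a non-zero holomorphic map to $V_\C$. Let $V'\subset V$ be the smallest
rational subspace which is stable under the generic Mumford--Tate group and whose
complexification contains the image of this map. Monodromy normalizes that group and
preserves that image. So $V'$ defines a sub-variation on $\widetilde\Sigma$, and it contains
$\lambda$ at every point.

There are only countably many rational subspaces of $V$. Hence, at a very general point
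$(F,Q,\mu)$ of $\widetilde\Sigma$, the space $V'$ is the smallest sub-Hodge structure with
$\lambda\in V'_\C$. At such a point $(F,Q)$ is generic. Apply Proposition \ref{key} to a
component $T$ of $T(\mu)$ of dimension at least $e$. We get $V'\subset V_0$, and therefore
\begin{equation}\label{dimC}
 \dim C(F,Q,V')\geq\dim C(F,Q,V_0)\geq e .
\end{equation}

The orthogonal projector onto $V'$ is a Hodge tensor. By (H3) it defines a morphism from
$\widetilde\Sigma$ to a variety finite over $U_d$. Let $W_j$ be the closure of the image, and
$\VV_j$ the image of the tautological projector on $W_j$. Then $\pi_j(W_j)=W$, so by
dimension $\widetilde\Sigma$ dominates $W_j\times S^4$. Thus \eqref{dimC} holds on a dense
subset of $W_j\times S^4$. The germs $C(F,Q,V')$ vary in an analytic family, so their
dimension is upper semicontinuous. It follows that every fibre of $\VV_j$ is $e$-flexible.
Lemma \ref{torelli} gives $h^{2,0}(\VV_j)<p_g$.

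Suppose now that $N_Y\subset\Sigma$. Above each point of $Y^\circ$ there is a point of $W_j$
at which $\VV_j$ contains the rational Hodge class $\lambda$. By (H3) and Baire's theorem,
some component $Y'$ of the Noether--Lefschetz locus of $\VV_j$ satisfies
$Y\subset\pi_j(Y')\subset\NL_d$. As $Y$ is a component, $Y=\pi_j(Y')$. Finally, if
$h^{2,0}(\VV_j)=0$ then $Y'=W_j$, so such an index $j$ accounts for only one $Y$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{B} and \ref{C}]
Let $V'\subset V$ be a fibre of some $\VV_j$ with $h^{2,0}(\VV_j)>0$, and let $Q$ be general.
Lemma \ref{torelli} gives (1) and (2) of Corollary \ref{B}.

Apply (H3) over $(F+QS^{d-4})\cap U_d$ to the inclusion of the constant Hodge structure $V'$
in $\VV$. Since $V'$ is flexible, we obtain a smooth curve mapping non-constantly to this
space, through $F$, over which $V'$ is a constant sub-variation. Let $Z$ be a smooth
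projective compactification of the total space of the family over this curve. By the global
invariant cycle theorem \cite{De71}, the image of $H^2(Z,\Q)\to H^2(X,\Q)$ contains $V'$. This
image is constant along the curve, so by Lemma \ref{torelli} it does not contain every
$2$-form. At a point of the component $Y'$ above, $V'$ also contains a non-zero divisor class.
This proves (3).

The closure of the union of the exceptional components is the union of the $\pi_j(W_j)$. So
the variety $W$ of Corollary \ref{C} equals $\pi_j(W_j)$ for some $j$, and
$h^{2,0}(\VV_j)>0$ since $W$ is not an exceptional component. Andr\'e's category of motives is
semisimple abelian \cite[Th\'eor\`eme 0.4]{An96}. The image of $H^2(Z)$ and its orthogonal
complement are therefore submotives of $H^2(X)$, and the orthogonal projector is motivated.
The last sentence of Corollary \ref{C} holds for all motivated cycles \cite{An96}.
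\end{proof}

\section{Exceptional components of primitive surfaces}

\subsection{A weighted polynomial and an abelian surface}\label{secg}

Give the variables $c,s,a$ the weights $1,2,3$, and let $\varepsilon=(3+\sqrt5)/2$. Define
\[
 p=\varepsilon s^2+ac,\qquad w=\tfrac12\bigl(ac^2+\sqrt5\,cs^2-as\bigr),\qquad
 g(c,s,a)=w^2-a^2p+ps(s^2-2p).
\]
Then $g$ is weighted homogeneous of degree $10$, and $\mu_{10}$ acts through the weights on the
smooth affine surface $F_g=\{g=1\}$. Note that
\begin{equation}\label{shape}
 g=-ca^3+(\text{lower powers of }a),\qquad
 g(0,s,a)=(\tfrac14-\varepsilon)a^2s^2+(\varepsilon-2\varepsilon^2)s^5 .
\end{equation}
Let $A$ be the Jacobian of the curve $y^2=x^5+1$, on which $\zeta\in\mu_{10}$ acts by
$(x,y)\mapsto(\zeta^2x,\zeta^5y)$. The surface $A$ is simple, since it has complex
multiplication by $\Q(\mu_5)$, a field with no imaginary quadratic subfield.

\begin{lem}\label{g}
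The polynomial $g$ is irreducible, and $\partial_ag$ and $\partial_sg$ are coprime. The surface
$F_g$ is equivariantly birational to $A$, and $H^1(F_g,\Q)=H^1(A,\Q)$.
\end{lem}

\begin{proof}
For $\kappa\in\C$, the congruence $(ax+w)^2\equiv x^5+\kappa$ modulo $x^2-sx+p$ is equivalent to
\[
 a(as+2w)=(p-\varepsilon s^2)(p-\varepsilon^{-1}s^2),\qquad w^2-a^2p+ps(s^2-2p)=\kappa .
\]
Where $a\neq0$, our formulas for $p$ and $w$ give the general solution of the first equation.
Hence $\{g=\kappa,\ a\neq0\}$ parametrizes the subschemes of length two of the curve
$y^2=x^5+\kappa$ that span a line $y=ax+w$ with $a\neq0$.

Take $\kappa=0$. The subschemes avoiding the cusp form an irreducible surface, and the others
form a set of dimension at most one. By \eqref{shape}, $a$ does not divide $g$ and $g$ is not a
proper power. So $g$ is irreducible.

It follows that $\{z^{10}=g\}\subset\PP(1,1,2,3)$ is an irreducible normal surface. The
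complement of the irreducible ample curve $\{z=0\}$ in it is $F_g$. Taking $\kappa=1$ shows
that $F_g$ is equivariantly birational to the symmetric square of $y^2=x^5+1$, hence to $A$. On
a resolution, the boundary of $F_g$ consists of the transform of $\{z=0\}$ and of exceptional
curves. Their classes are linearly independent, so removing them does not change $H^1$.

Let $q$ be a common irreducible factor of $\partial_ag$ and $\partial_sg$. It is weighted
homogeneous, and by \eqref{shape} $q(0,s,a)$ divides $s$. So $q$ has degree $2$ and does not
involve $a$. It must then divide the leading coefficient $-3c$ of $\partial_ag$, which is absurd.
\end{proof}

\subsection{A variation with two holomorphic forms}

Let $\mathcal H$ be the space of binary forms $h(u,v)$ of degree $10$ with distinct roots. Let
$C_h$ be the smooth plane curve with affine part $F_h=\{h=-1\}$, and let $\mu_{10}$ act on it by
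scaling $(u,v)$. Every non-trivial character has multiplicity $8$ in $H^1(C_h)$ and in
$H^1(F_h)$. The holomorphic forms of character $\zeta^k$, for $1\leq k\leq9$, are the forms
$P(u,v)(u\,dv-v\,du)$ with $\deg P=k-2$.

The characters of $H^1(A)$ are the four primitive ones. The holomorphic forms $\alpha=dx/y$ and
$x\,dx/y$ have characters $\zeta^{-3}$ and $\zeta^{-1}$. Therefore
\[
 N_h=\bigl(H^1(A,\Q)\otimes H^1(C_h,\Q)\bigr)^{\mu_{10}}
\]
has dimension $32$, and $N_h^{2,0}$ has the basis $\alpha\wedge\beta_u$, $\alpha\wedge\beta_v$,
where $\beta_l=l\,(u\,dv-v\,du)$.

\begin{lem}\label{N}
For very general $h$, the Hodge structure $N_h$ has no non-zero Hodge class. There is a Zariski
dense set $\mathcal H'\subset\mathcal H$ such that, for $h\in\mathcal H'$, the structure $N_h$
has a non-zero Hodge class and has no sub-Hodge structure with one-dimensional $(2,0)$-part.
\end{lem}

\begin{proof}
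The field $\Q(\mu_5)$ acts on $N_h$ through $A$. Let
$L=\alpha\otimes H^1(C_h)_{\zeta^3}$ be the eigenspace containing $N_h^{2,0}$. Put
$\bar R=\C[u,v]/(\partial_uh,\partial_vh)$. By Griffiths' theory for the plane curve $C_h$, we
have $L^{2,0}=\bar R^1$ and $L^{1,1}=\bar R^{11}$, of dimensions $2$ and $6$. Up to a constant,
a deformation of $h$ acts by multiplication by its class in $\bar R^{10}$.

Through the polarization, a class $\nu\in N_{h,\R}$ defines a functional $\ell_\nu$ on $L$.
Every functional arises in this way, and $\ell_\nu\neq0$ if $\nu$ is rational and non-zero. The
class $\nu$ has type $(1,1)$ if and only if $\ell_\nu$ vanishes on $L^{2,0}$. If this holds for
all nearby $h$, then $\ell_\nu$ also vanishes on $\bar R^1\bar R^{10}=\bar R^{11}$. This proves
the first assertion.

For the second we use Green's density argument \cite[Prop.~5.20]{VoB}. At $h_0=u^{10}+v^{10}$,
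choose a real class $\nu_0$ of type $(1,1)$ such that $\ell_{\nu_0}$ extracts the coefficient of
$u^5v^6$. The deformations $u^4v^6$ and $u^5v^5$ show that $h\mapsto\ell_{\nu_0}|_{L^{2,0}}$ is
a submersion at $h_0$. Hence, for rational $\nu$ near $\nu_0$, the Hodge loci $Z_\nu$ are smooth
of codimension two, and their union is dense in a neighbourhood of $h_0$. Let $\mathcal H'$
consist of their very general points.

Suppose that at such a point $N_h=N_1\oplus N_2$, with $N_i^{2,0}$ spanned by a linear form
$l_i$. The decomposition persists along $Z_\nu$. If $\Theta\subset\bar R^{10}$ is the image of
the tangent space to $Z_\nu$, we get $l_1\Theta\cap l_2\Theta=0$ in $\bar R^{11}$. But
multiplication by $l_i$ maps $\bar R^{10}$ onto $\bar R^{11}$, since
$\bar R/(l_i)\simeq\C[t]/(t^9)$. As $\Theta$ has codimension two, both spaces $l_i\Theta$ have
dimension at least $4$. This is impossible in a space of dimension $6$.
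\end{proof}

\subsection{The surfaces and their monodromy}

Fix $n\geq30$ and $d=10n$. Set
\[
 \Phi_h=g(c,s,a)+h(u,v),\qquad E=S^n\oplus S^{2n}\oplus S^{3n}\oplus S^n\oplus S^n .
\]
To $f=(f_c,f_s,f_a,f_u,f_v)\in E$ we attach the surface $X=\{\Phi_h(f)=0\}$, of degree $d$.
Since $g$ is reduced, the critical locus $\Crit\subset\C^5$ of $\Phi_h$ has dimension at most
one. So it is a condition of codimension at least four on $f$ for $X$ to be singular at a given
point of $\PP^3$. Hence, for every $h$, the set $E_h\subset E$ on which $X$ is smooth is open and
dense. Let $\mathcal E\subset\mathcal H\times E$ be the union of the $\{h\}\times E_h$.

Let $\Gamma$ be the monodromy group of $\VV$ over $E_h$, let $V^\fix$ be its space of
invariants, and let $V^\van$ be the orthogonal complement.

\begin{lem}\label{big}
The Zariski closure of $\Gamma$ contains $\mathrm{SO}(V^\van)$.
\end{lem}

\begin{proof}
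Choose $x\neq0$ in $\C^4$ and a general point $y$ of $\{\Phi_h=0\}$. No partial derivative of
$\Phi_h$ vanishes at $y$. Let $f^0$ be general subject to $f^0(x)=y$ and
$d\Phi_h\circ df^0=0$ at $x$. The second derivatives of $f^0$ at $x$, and its $1$-jet at any
other point of $\PP^3$, are unconstrained. So the surface $X^0$ has an ordinary node at $[x]$ and
no other singularity. Take a general base point $f$ near $f^0$. Let $\delta$ be the vanishing
class and $r_\delta$ its reflection.

Let $\Gamma_i\subset\Gamma$ be the monodromy group obtained by varying only the $i$-th component
$f_i$, of degree $n_i$. It is normal in $\Gamma$ by \cite[Lemma 1.5]{No}. It contains $r_\delta$,
because varying $f_i$ is transverse to the discriminant at $f^0$. Replace $f_i$ in $\Phi_h(f)$ by
a new variable. We get an irreducible threefold $\mathcal G_i\subset\PP(1,1,1,1,n_i)$. In the
embedding by $\mathcal O(n_i)$, our surfaces are its hyperplane sections.

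The Radon transform is an equivalence on perverse sheaves modulo constant ones \cite{Br}. Applied
to the intersection complex of $\mathcal G_i$, this shows that the $\Gamma_i$-module $H^2(X,\C)$
has at most one non-trivial simple constituent. So the orthogonal complement $V_i$ of
$V^{\Gamma_i}$ is irreducible, and it contains $\delta$. By normality each $V_i$ is stable under
$\Gamma$, so the five spaces $V_i$ coincide. Every divisorial component of $E\smallsetminus E_h$
meets a general translate of one of the five summands of $E$ transversally at some point. Hence
the meridians act trivially on $V_i^\perp$, and $V_i=V^\van$.

Fix $i$, and let $\Gamma'\subset\Gamma_i$ be generated by the $\Gamma_i$-conjugates of
$r_\delta$. We claim that $\Gamma'\delta=\Gamma_i\delta$. The threefold $\mathcal G_i$ has a
smooth hyperplane section, so it has finitely many singular points. In the dual projective space
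$\check\PP$, the singular sections form the union of the dual variety and of the arrangement
$\mathcal D$ of hyperplanes dual to these points. The dual variety is irreducible, with local
monodromy $r_\delta$. So $\Gamma_i/\Gamma'$ is a quotient of
$\pi_1(\check\PP\smallsetminus\mathcal D)$.

Let $\Lambda\subset\check\PP$ be the linear space of hyperplanes tangent to $\mathcal G_i$ at
the node of $X^0$. As $y$ is general, the line of the cone $\PP(1,1,1,1,n_i)$ above $[x]$
contains no singular point of $\mathcal G_i$, except perhaps the vertex. Forms of degree $n_i$
that are singular at $[x]$ separate the other points of $\PP^3$. Hence the members of
$\mathcal D$ cut out distinct hyperplanes of $\Lambda$, and a general line in $\Lambda$ is
transverse to $\mathcal D$. By Zariski's theorem, $\pi_1(\check\PP\smallsetminus\mathcal D)$ is
generated by loops of one-nodal sections in $\Lambda$. When pushed off the dual variety, such
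loops preserve $\pm\delta$. This proves the claim.

Thus $\Gamma'$ is generated by the reflections in a single $\Gamma'$-orbit of roots, and this
orbit spans $V^\van$. By \cite[4.4.2]{De80}, $\Gamma'$ is finite or Zariski dense in
$\mathrm O(V^\van)$. If it were finite, then $\Gamma_i$ would be finite. The periods would then be
constant as $f_i$ varies, and the infinitesimal Torelli theorem would give
$S^{n_i}\cdot(\partial_i\Phi_h)(f)\subset J^d$. This contradicts $\dim J^d\leq16$.
\end{proof}

Away from $\{g(f)=0\}$, rescaling $f(x)$ so that $g=1$ defines a morphism from $X$ to
$(F_g\times F_h)/\mu_{10}$. We obtain a rational map $X\dashrightarrow(A\times C_h)/\mu_{10}$.
Let $\omega_u,\omega_v$ be the pull-backs of $\alpha\wedge\beta_u$ and $\alpha\wedge\beta_v$. For
general $f$ they are non-zero, since the $1$-jet of $f$ at a point is arbitrary. Their ratio is
$f_u/f_v$.

\begin{lem}\label{fixed}
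For every $h$ there is an isomorphism $N_h\simeq V^\fix$. For general $f$, the $(2,0)$-part of
$V^\fix$ is spanned by $\omega_u$ and $\omega_v$.
\end{lem}

\begin{proof}
Take the closure of the graph of the above map over $\mathcal E$. As a correspondence it induces
a morphism of variations $N_h\to V$, which agrees with pull-back where the map is defined. This
morphism is injective on the $(2,0)$-part at a general point. Its kernel thus consists of Hodge
classes, and is zero by Lemma \ref{N}. Since $\mathcal E$ is connected, the morphism is injective
everywhere. Its image lies in $V^\fix$, as $N_h$ does not depend on $f$. It remains to prove that
$\dim V^\fix\leq32$.

Let $Z^\circ=\{\Phi_h=0\}\smallsetminus\Crit$ and
$\mathcal X=\{(f,[x])\in E\times\PP^3:f(x)\in Z^\circ\}$. The variety $\mathcal X$ is smooth, and
the family over $E_h$ is a dense open subset of it. By \cite{De71}, $V^\fix$ is a quotient of
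$H^2(\mathcal X)/\Q\eta$, where $\eta$ is the hyperplane class of $\PP^3$. By the Gysin sequence,
this space injects into $H^2$ of the $\C^*$-bundle of pairs $(f,x)$. That bundle is an affine
bundle over $(\C^4\smallsetminus0)\times Z^\circ$. Hence $\dim V^\fix\leq b_2(Z^\circ)$.

Since $\Crit$ has codimension at least four, a second Gysin sequence gives
$b_2(Z^\circ)=b_3(\C^5\smallsetminus\{\Phi_h=0\})$. The fibre $\{\Phi_h=1\}$ is homotopy
equivalent to the join of $F_g$ and $F_h$, compatibly with monodromy \cite{Ok}. Both factors are
connected. So this fibre has $H^2=0$ and $H^3=H^1(F_g)\otimes H^1(F_h)$. The Wang sequence and
Lemma \ref{g} now give
\[
 b_2(Z^\circ)=\dim\bigl(H^1(A)\otimes H^1(F_h)\bigr)^{\mu_{10}}=32 . \qedhere
\]
\end{proof}

\subsection{Primitivity}

\begin{prop}\label{prim}
For $h\in\mathcal H'$ and very general $f$, the surface $X$ is primitive.
\end{prop}

\begin{proof}
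Let $\phi\colon X\dashrightarrow X'$ be dominant of degree at least two, with $p_g(X')>0$. The
pull-back of the transcendental cohomology of $X'$ is a sub-Hodge structure $H\subset V$ with
$H^{2,0}=\phi^*H^{2,0}(X')\neq0$. By (H1) and Lemma \ref{big}, it is stable under
$\mathrm{SO}(V^\van)$. So either $H\supset V^\van$ or $H\subset V^\fix$.

In the first case $H^{2,0}$ has codimension at most two in $S^{d-4}$. It then contains $PS^1$ for
some non-zero $P\in S^{d-5}$, as this imposes at most eight linear conditions on $P$. So all
ratios of linear forms come from $X'$, and $\phi$ is birational. This is a contradiction.

In the second case, Lemmas \ref{N} and \ref{fixed} show that both $\omega_u$ and $\omega_v$ come
from $X'$. Hence so does the function $t=f_u/f_v$. For very general $t$ consider the curve
$X_t=X\cap\{f_u=tf_v\}$. By Bertini's theorem it is a smooth complete intersection, and hence
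irreducible. The map $\phi$ induces a morphism $\phi_t\colon X_t\to X'_t$ of degree $\deg\phi$ onto
a smooth curve.

Choose $v_t$ with $v_t^{10}h(t,1)=-1$, and put $\rho=v_t/f_v$. Then
$(\rho f_c,\rho^2f_s,\rho^3f_a)$ maps $X_t$ rationally to $F_g$, and so gives a morphism
$\sigma\colon X_t\to A$. Since $\beta_v=-v^3\,dt$, the restriction of $\omega_v/dt$ to $X_t$ is a
non-zero multiple of $\sigma^*\alpha$. Thus $\sigma^*\alpha$ comes from $X'_t$.

Let $K$ be the kernel of the map $\operatorname{Jac}X_t\to\operatorname{Jac}X'_t$. The form
$\alpha$ vanishes on the image in $A$ of the identity component of $K$. As $A$ is simple, this
image is zero, so the image of $K$ is finite. Consequently there is a torsion point $\kappa\in A$
such that
\begin{equation}\label{pairs}
 \sigma(x')=\sigma(x)+\kappa
\end{equation}
for infinitely many pairs of distinct points $x,x'\in X_t$.

We now count parameters. Fix $t$, $v_t$ and $\kappa$, and a dense open set
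$F_g^\circ\subset F_g$ which embeds in $A$. For general $f$, all but finitely many points of $X_t$
map into $F_g^\circ$; we consider only such points. For distinct $x,x'\in\PP^3$ the values $f(x)$
and $f(x')$ are arbitrary. The conditions $x\in X_t$, $x'\in X_t$ and \eqref{pairs} have
codimension two each, and together they have codimension six in $E$. Since
$\dim(\PP^3\times\PP^3)=6$, a general $f$ admits only finitely many such pairs. There are countably
many $\kappa$ and $(f,t)$ is very general, so we have a contradiction.
\end{proof}

\begin{lem}\label{spec}
If an irreducible subvariety of $U_d$ contains a primitive surface $X_0$, then its very general
member is primitive.
\end{lem}

\begin{proof}
Suppose not. After a base change there is a family over a smooth curve germ, with special fibre
$X_0$, whose generic fibre has a dominant map $X_\eta\dashrightarrow X'_\eta$ of degree at least
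two with $p_g(X'_\eta)>0$. The valuation of $X_0$ restricts to a divisorial valuation on the
function field of $X'_\eta$. After a further base change, this is the valuation of a component
$X'_0$ of a semistable model of $X'_\eta$. A parameter on the curve is a uniformizer for both
valuations. So the map of models is \'etale at the generic point of $X_0$.

Take a non-zero regular $2$-form on $X'_\eta$. Rescale it so that its pull-back is regular and
non-zero on $X_0$. It then restricts to a rational form on $X'_0$ whose pull-back is holomorphic,
and taking the trace shows that this form is holomorphic. So $p_g(X'_0)>0$, and by primitivity
$X'_0$ is birational to $X_0$. In a semistable degeneration $p_g(X'_\eta)\geq p_g(X'_0)$. Hence
every $2$-form on $X_\eta$ comes from $X'_\eta$. This is impossible, because the canonical map of
$X_\eta$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
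Let $W_h\subset U_d$ be the closure of the image of $E_h$. By Lemma \ref{g}, the common zeros of
$\partial_ag,\partial_sg,\partial_uh,\partial_vh$ in $\C^5$ form a set of dimension at most one.
For general $f$ their pull-backs are therefore a regular sequence, of degrees $7n,8n,9n,9n$. Such
a sequence has no syzygy in degree $10n$. Differentiating $f\mapsto\Phi_h(f)$, we find
\[
 \dim W_h\geq\binom{3n+3}3+\binom{2n+3}3+2\binom{n+3}3
 =\frac{37}6n^3+15n^2+\frac{77}6n+4 .
\]
For $n\geq30$ this exceeds $200n^2+2=\dim U_d-p_g$.

Let $h\in\mathcal H'$. By Lemmas \ref{N} and \ref{fixed}, $W_h$ lies in a component $Y_h$ of
$\NL_d$. This component is exceptional by the above inequality. Its very general member is
primitive by Proposition \ref{prim} and Lemma \ref{spec}.

Suppose that there were only finitely many distinct $Y_h$. Since $\mathcal H'$ is Zariski dense,
their union would contain the image of $\mathcal E$. But at a very general point of $\mathcal E$
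there is no non-zero Hodge class in $V^\fix$, by Lemmas \ref{N} and \ref{fixed}. There is none in
$V^\van$ either, by Lemma \ref{big}. So the $Y_h$ are infinite in number.
\end{proof}

\end{document}
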